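\documentclass[11pt,reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tg}{\tilde g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\bA}{\mathbf A}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\dv}{div}

\title[Inverse scattering for exponentially Euclidean metrics]{Inverse scattering at fixed energy for exponentially Euclidean metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a Riemannian manifold of dimension $n\geq3$ with one end, on which the metric tends exponentially to the Euclidean one, is determined up to isometry by its scattering matrix at a single frequency. If an exponentially decaying potential is present, the manifold, the metric and the potential are determined up to the conformal gauge.
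\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to recover a Riemannian manifold from the scattering matrix $\mc S_{g,V}(\lambda)$ of $-\Delta_g+V$ at one frequency, when the metric is unknown everywhere and is Euclidean only in the limit at infinity.

When the metric is known, the classical hypothesis is exponential decay. In $\R^n$, $n\geq3$, uniqueness was proved under this hypothesis in \cite{Nov} for potentials and in \cite{ER} for magnetic potentials; see also \cite{UV,PSU}. On a known surface with Euclidean ends it was proved in \cite{GST} and, with a magnetic term, by Pohjola and Tzou \cite{PT}, under stronger decay and a topological condition. Schwartz decay is not enough in the plane \cite{GN}. For an unknown metric, asymptotic expansions at infinity were recovered in \cite{JSB}, but these do not see exponentially small terms.

For compactly supported perturbations the question is the anisotropic Calder\'on problem at a nonzero frequency. At zero frequency, a solution of that problem was recently announced in \cite{OAI}. Related methods recover a potential on a known compact manifold \cite{CJLT}. At nonzero frequency the metric has been recovered when it is real-analytic \cite{CLLT}, when it is close to a conformally Euclidean one \cite{MS}, and at high frequency under assumptions on the geodesics \cite{CKSU}. All of these results start from a boundary or a known region. No such region is available below.

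We call $(M,g,V)$ \emph{exponentially Euclidean} if $(M,g)$ is a smooth connected Riemannian manifold without boundary, $V$ is smooth and real, and the complement of a compact set is identified with the exterior of a ball in $\R^n$, on which
\[|\pl^\nu(g-g_0)|+|\pl^\nu V|\leq C_\nu e^{-\gamma|x|}\]
for some $\gamma>0$ and all $\nu$. Here $g_0$ is the Euclidean metric, and $\Delta_g=\dv\nabla$.

\begin{theorem}\label{main}
Let $(M_j,g_j,V_j)$, $j=1,2$, be exponentially Euclidean of dimension $n\geq3$. Suppose that $\mc S_{g_1,V_1}(\lambda)=\mc S_{g_2,V_2}(\lambda)$ for one $\lambda>0$. Then there are a diffeomorphism $\Psi:M_1\to M_2$ and a smooth function $c>0$, with $\Psi-\mathrm{Id}$ and $c-1$ exponentially decaying, such that
\[\Psi^*g_2=c^{\frac4{n-2}}g_1,\qquad \lambda^2-V_2\circ\Psi=c^{-\frac4{n-2}}\Big(\lambda^2-V_1+\frac{\Delta_{g_1}c}{c}\Big).\]
If $V_1=V_2=0$, then $c=1$ and $\Psi$ is an isometry.
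\end{theorem}

Such pairs $(\Psi,c)$ preserve $\mc S_{g,V}(\lambda)$, so the conclusion is optimal. The rate $\gamma$ is arbitrary. Nothing is assumed about the size of the perturbation, the topology or the geodesic flow. We do not treat magnetic terms, several ends, or $n=2$.

Our approach is to construct an operator which intertwines the two equations, and then to show that it is local. Equality of the scattering matrices gives such an operator, with a kernel that decays away from the diagonal. Here we start from the Paley--Wiener density argument of \cite{UV,PSU,PT}. The kernel is not unique, and we choose it to have minimal norm in a weighted space, as in H\"ormander's method for $\bar\pl$ \cite{H65}.

The main new ingredient is the weight. It is essentially the squared distance of a conformal metric $\omega^2g_1$ of \emph{negative curvature}, and its convexity yields a Carleman estimate on $M_2\times M_1$ which is uniform in $\omega$. The kernel is then concentrated within distance $1/\omega$ of the diagonal. This forces the two metrics to be close, which in turn allows a larger $\omega$. In the limit $\omega$ is infinite near infinity, and the equations agree there.

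The idea of playing the range of a transfer operator against the difference of the metrics, by cancelling a Taylor polynomial and interpolating, is due to \cite{OAI}, where it is carried out with a mixed Green kernel on shrinking spheres. We use no result of that paper, since after an inversion our estimate also gives the continuation into the interior. Our gauge condition is a conformal variant of that in \cite{MS}. The identification of points by values of solutions follows \cite{LLS,CLLT,OAI}.

Section \ref{geo} constructs the conformal metrics and the weights, and Section \ref{carl} proves the Carleman estimates. In Section \ref{scat} we derive the intertwining kernel from the scattering matrix. Section \ref{inf} shows that the equations agree near infinity. Sections \ref{gauge} and \ref{last} complete the proof.

\section{Negatively curved conformal metrics on a Euclidean end}\label{geo}

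\subsection{Manifolds with a Euclidean end}
If $L=\Delta_g+q$ and $c>0$, then
\begin{equation}\label{conf}
c^{-\frac{n+2}{n-2}}Lc=\Delta_{g'}+q',\qquad g'=c^{\frac4{n-2}}g,\quad q'=c^{-\frac4{n-2}}(q+\Delta_gc/c).
\end{equation}
We call this change, combined with a diffeomorphism, a gauge transformation.

Let $L_j=\Delta_{g_j}+q_j$, $j=1,2$, have smooth real coefficients on connected manifolds $M_j$ without boundary, each the union of a compact set and the end $E=\{|x|\geq1\}\subset\R^n$. With $\eta_0=\eta_0(n)$ small, we assume the following.
\begin{itemize}
\item[(A1)] $g_1|_E$ extends to a metric $g$ on $\R^n$ with $|\pl^\nu(g-g_0)|\leq C_\nu\jb x^{-1-|\nu|}$, where $C_\nu\leq\eta_0$ for $|\nu|\leq3$. Also $\pl^\nu q_1=O(\jb x^{-|\nu|})$.
\item[(A2)] $h=(g_2-g_1,q_2-q_1)$ decays exponentially with all derivatives.
\item[(A3)] A solution of $L_ju=0$ on $M_j$ which decays faster than every power of $|x|$ is zero.
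\end{itemize}
Functions on $\R^n$ are pulled back to $M_j$ by a fixed smooth map which is the identity on $E$ and sends the rest into the unit ball. For $(x,y)\in M_2\times M_1$ we put $X=(x,y)$ and $v=x-y$. We fix a cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Two numbers $0<\eps\ll\delta\leq1/100$, depending only on $n$, will be fixed, $\delta$ first. We write $s^{\pm0}$ for $s^{\pm C\eps}$ with $C=C(n)$. Unless stated otherwise, constants in $\ls$ are independent of the parameters $a,b,k$ introduced below.

\subsection{Conformal factors}
Let $\phi_0$ be the radial function with $\phi_0(0)=0$ and
\[r\phi_0'(r)=\beta(r):=\frac1{10}\,\frac{\log(1+r^2)}{1+\log(1+r^2)}.\]
Then $\omega_0=e^{\phi_0}$ satisfies $\jb x^{1/11}\ls\omega_0\leq\jb x^{1/10}$. For $0<b\leq a\leq2$ define $\omega=\omega_{a,b}=e^\phi$ by
\[\int_0^{\phi(x)}\frac{dt}{T(t)}=\phi_0(x),\qquad T(t)=\frac{1+ae^{\eps t}}{1+be^{\eps t}}.\]
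Thus $\omega_{a,a}=\omega_0$, and $\omega$ increases with $|x|$, $a$ and $1/b$. Let $R(a)$ be the radius at which $\phi_0=\eps^{-1}\log(1+1/a)$. As $b\to0$, we have $\omega_{a,b}\to\infty$ for $|x|\geq R(a)$, while inside this sphere the limit is $\omega_{a,0}\asymp_a(R(a)-|x|)^{-1/\eps}$. We set $R(0)=\infty$ and $\omega_{0,0}=\omega_0$.

Let $d$ be the distance of $\tg=\omega^2g$ on $\R^n$, and put
\[\rho=d^2/2,\qquad s=(1+d(0,\cdot)^2)^{1/2}.\]
We write $\rho_0$ for $\rho$ when $\omega=\omega_0$.

\begin{lemma}\label{curv}
The metric $\tg$ is complete, and
\[s\asymp\omega\jb x/T(\phi),\qquad \jb x\ls s\ls\omega^{12},\qquad \omega\jb x\ls s^{1+0}.\]
Its sectional curvatures are at most $-cs^{-2-0}$. Measured with $\tg$, we have $|\nabla^j\mathrm{Rm}|\ls s^{-2-j}$ and $|\nabla^{j+1}\phi|\ls s^{-1-j}$.
\end{lemma}
\begin{proof}
We have $1\leq T\leq3e^{\eps t}$, $0\leq T'\leq\eps T$ and $|T^{(j)}|\leq C_jT$. Since $d\phi=T(\phi)d\phi_0$, it follows that $|\pl^\nu\phi|\ls(T/\jb x)^{|\nu|}$ for $\nu\neq0$. Hence $\tg$ has bounded geometry at the scale $s'=\omega\jb x/T$, and $s'$ is Lipschitz for $\tg$. This gives $s'\ls s$. Along a ray,
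\[\pl_r(r\omega/T)=\omega\big(1/T+\beta(1-T'/T)\big)\gs\omega,\]
so $s\ls s'$. The other comparisons and the derivative bounds follow, and $\omega\geq1$ gives completeness.

The sum of two eigenvalues of the Euclidean Hessian of $\phi_0$ is $\beta'/r$ or $2\beta/r^2$. Both are at least $c\jb x^{-2}\log^{-2}(2+|x|)$. The curvature of $g$ and the error in passing to the $g$-Hessian are $O(\eta_0\jb x^{-3})$. Moreover $\nabla^2_g\phi\geq T\nabla_g^2\phi_0$. The curvature bound now follows from the inequality $\sec_{\tg}(\Pi)\leq\omega^{-2}(\sec_g(\Pi)-\mathrm{tr}_\Pi\nabla_g^2\phi)$ for two-planes $\Pi$.
\end{proof}

The constants in $s\asymp s'$ and $|\mathrm{Rm}|\ls s^{-2}$ depend only on $n$, and not on $\eps$. Since $\tg$ is a Cartan--Hadamard metric, $\rho$ and $s$ are smooth and convex.

Define the successor $b'$ of $b$ by $1/b'=1/b+\eps/100$. From $T_{b'}\leq(b/b')T_b$ and $T_b\leq a/b$ we get $\phi_{b'}\leq\phi_b+a\eps\phi_0/100$. A geodesic from $x$ to $y$ stays in a Euclidean ball of radius $C\jb X$, because $s$ is convex and $\omega/T$ increases with $|x|$. Therefore
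\begin{equation}\label{succ}
\omega_{a,b'}\leq\jb x^{\eps/500}\omega_{a,b},\qquad \rho_{a,b'}\ls\jb X^{\eps/250}\rho_{a,b}.
\end{equation}

Applying \eqref{conf} with $c=\omega^{(n-2)/2}$ to $L_2$ and $L_1$ gives operators
\[P=\Delta_{\tg_2}+\tilde q_2\ \text{ in }x\in M_2,\qquad Q=\Delta_{\tg_1}+\tilde q_1\ \text{ in }y\in M_1.\]
Our estimates will hold for those $a,b$ for which
\begin{equation}\tag{H}
\sum_{|\nu|\leq4}|\pl^\nu h|\leq C_*\,\omega^{-(n+1)/2}\jb x^{-2n}\quad\text{on }E.
\end{equation}
Constants may depend on $C_*$. Since $n\geq3$, Lemma \ref{curv} and (H) give, for $j\leq3$,
\begin{equation}\label{pert}
|\nabla^j\tilde q_1|\ls s^{-\frac16-j},\qquad |\nabla^j(\tg_2-\tg)|+|\nabla^j(\tilde q_2-\tilde q_1)|\ls s^{-2-j}.
\end{equation}
In particular, the Hessians of a function $\varphi$ for $\tg_2$ and $\tg$ differ by $O(s^{-3}|\nabla\varphi|)$.

\subsection{The distance function}
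Put $S=\max(s_x,s_y)$ and $\sigma=\min(s_x,s_y)$, where $s_x=s(x)$. For a tangent vector $Z=(Z_x,Z_y)$ at $(x,y)$, the difference $Z_x-Z_y$ is defined by parallel transport along the geodesic. The part of $Z$ normal to that geodesic is $Z^\perp$. We denote the Hessian by $\rho''$ and its blocks by $\rho_{xx}$, $\rho_{xy}$, $\rho_{yy}$.

\begin{lemma}\label{dist}
For the metric $\tg$ we have
\begin{gather}
\rho''(Z,Z)\geq|Z_x-Z_y|^2\geq d^{-2}|Z\rho|^2,\qquad \rho''(Z,Z)\gs d^2S^{-2-0}|Z^\perp|^2,\label{D1}\\
\tg\leq\rho_{xx}\leq C(n)(1+d/s_x)\tg,\qquad |\rho_{xy}|\leq1,\label{D2}\\
\rho_{xx}(Z_x,Z_x)\gs d\,s_x^{-1-0}|Z_x^\perp|^2\quad\text{if }d\geq s_x/2,\label{D3}\\
|\nabla_x^i\nabla_y^{3-i}\rho|\ls(S/\sigma)^{(i-1)/2}\quad\text{if }s_x\leq s_y,\ 0\leq i\leq3.\label{D4}
\end{gather}
If $d\leq S/2$, then $|\nabla^3\rho|\ls dS^{-2}$. Moreover
\[s^{-1}(\tg-ds^2)\leq s''\leq C(n)s^{-1}\tg,\qquad|\nabla^3s|\ls s^{-3/2}.\]
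\end{lemma}
\begin{proof}
Parametrize the geodesic by $[0,1]$, and let $J$ be the Jacobi field with end values $Z$. Then
\[\rho''(Z,Z)=\int_0^1|J'|^2+d^2\,|{\sec}|\,|J^\perp|^2.\]
Since $s\leq S$ on the geodesic, this and the first variation formula give \eqref{D1}. On the initial segment of length $s_x/2$ we have $s\asymp s_x$. Keeping only this segment gives \eqref{D3}, and a test field supported in it gives the upper bound for $\rho_{xx}$. The bound for $\rho_{xy}$ holds because $\exp_x^{-1}$ is $1$-Lipschitz.

The curves $\exp(tJ)$ differ by $O(t^2)$ from the geodesics with the same endpoints, so their energy equals $\rho(\exp tZ)+O(t^4)$. Its cubic term gives
\begin{align*}
|\nabla^3\rho(Z,Z,Z)|&\ls\int_0^1d^2s^{-3}|J||J^\perp|^2+d\,s^{-2}|J||J^\perp||J'|\\
&\ls\rho''(Z,Z)\,\sup\big(s^{-1/2}|J|\big).
\end{align*}
Let $s_x\leq s_y$, $|Z_x|\leq1$ and $|Z_y|\leq(S/\sigma)^{1/2}$. Then $\rho''(Z,Z)\ls S/\sigma$. By convexity, $|J|\leq1+|Z_y|\,d(x,\cdot)/d$. This is $O(1)$ if $S\leq4\sigma$, and otherwise it is $O(1+(\sigma+s)(S\sigma)^{-1/2})$. So the supremum is bounded, and polarization proves \eqref{D4}. The nonsymmetric part of $\nabla^3\rho$ is a contraction of $\mathrm{Rm}$ with $\nabla\rho$, which satisfies the same bounds.

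The tensor $\nabla^3\rho$ vanishes on the diagonal, so the bound for $d\leq S/2$ follows by scaling. The statements about $s$ follow from $s^2=1+2\rho(0,\cdot)$.
\end{proof}

\subsection{Construction of the weight}
For $1\leq k\leq\infty$ define $F=F_k$ by
\[F(0)=0,\qquad F'(t)=(1+t)^\eps(1+t/k)^{-2\eps}.\]
It increases with $k$, and $|F^{(j+1)}|\leq C_j\eps(1+t)^{-j}F'$ for $j\geq1$. We have $S^{-0}\ls F'(\rho)\ls S^{+0}$. By \eqref{D1},
\begin{equation}\label{Fconv}
(F\circ\rho)''\geq\tfrac12F'(\rho)\rho''.
\end{equation}

We must modify $F(\rho)$ where one variable is near the compact part of $M_j$, about which nothing is known. Let $p=5+\delta/2$. Choose an increasing function $\Theta$ with $\Theta(z)=z^p$ for $z\leq2$, with $\Theta'(z)=Cz^{-\delta}$ for $z\geq3$, and with $-\delta\leq z\Theta''/\Theta'\leq5$. For $\sigma=s_x\leq s_y=S$ and $S$ large, put
\begin{gather*}
\varphi=\chi(\sigma S^{-1/4})F(\rho(0,y))+(1-\chi(\sigma S^{-1/4}))F(\rho(x,y))+\kappa,\\
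\kappa=\chi(\sigma S^{-1/2})\,S^{p/4}\,\Theta(\sigma S^{-1/4}).
\end{gather*}
Define $\varphi$ symmetrically for $s_y\leq s_x$, and cut it off smoothly where $S$ is bounded. Then $\varphi=F(\rho)$ if $\sigma\geq2S^{1/2}$, and $\varphi=F(\rho)+O(S^{3/2})$ elsewhere. If $s_x\leq s_y^{1/4}$, the variables separate: $\varphi=s_x^p+F(\rho(0,y))$. With $\kappa'=\pl_\sigma\kappa$,
\begin{equation}\label{kappa}
\kappa'\asymp S^{1+\delta/8}\ \text{ at }\sigma\asymp S^{1/4},\qquad \kappa'\asymp S^{1-\delta/8}\ \text{ at }\sigma=S^{1/2}.
\end{equation}
Thus $\kappa$ dominates where $F(\rho)$ is switched on, and is negligible where it is itself switched off.

\subsection{The intertwining equation}\label{inter}
Let $\mc J$ be multiplication by $1-\ch(|x|)$, viewed as a map from functions on $M_1$ to functions on $M_2$, where $\ch=\chi$. The differential operator $W=L_2\mc J-\mc JL_1$ has exponentially decaying coefficients. We study the equation
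\begin{equation}\label{int}
L_2\bA+BL_1=W,
\end{equation}
which says that $\mc J-\bA$ maps solutions of $L_1$ to solutions of $L_2$.

Let $G(x,y)$ be a fundamental solution of $L_2$ on a uniform neighbourhood of the diagonal, with the usual bounds $|\nabla^jG|\ls d_{g_2}^{2-n-j}$. Let $G_\omega$ have kernel $\chi(C\omega(y)d_{g_2}(x,y))G(x,y)$, with $C$ large. By a \emph{solution} of \eqref{int} we mean one for which the kernels
\[\alpha=(A,B),\qquad A=\bA-G_\omega W,\]
are in $L^2_{\rm loc}$. The equation then reads
\[L_{2,x}A+L_{1,y}B=\mu:=W-L_2G_\omega W.\]
The kernel $\mu$ is smooth and supported in $|v|\ls1/\omega$. Changing $\omega$ changes $A$ by a smooth, exponentially decaying kernel supported in the larger of the two such tubes; we keep the same name for the solution. To any solution we may add
\[\mc DK=(L_{1,y}K,-L_{2,x}K),\qquad K\in H^2_{\rm loc}.\]

Multiply $A,B,\mu,K$ by $(\omega_x\omega_y)^{-n/2}$ and, respectively, by $\omega_x/\omega_y$, $\omega_y/\omega_x$, $1/(\omega_x\omega_y)$, $\omega_x\omega_y$. The equations above then hold with $P,Q$ in place of $L_2,L_1$. We denote by $\|\cdot\|_\varphi$ the norm of the rescaled kernels in $L^2(e^\varphi dV_{\tg_2}dV_{\tg_1})$. Under (H), the rescaled $\mu$ is $O(\omega^{-(n+1)/2}\jb x^{-2n})$ and is supported in $d\ls1$. Hence
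\begin{equation}\label{mu}
\|\mu\|_\varphi\ls1.
\end{equation}

Finally we fix the gauge. Let $a_0\in\{0,1\}$. We say that $L_1,L_2$ are \emph{normalized at $R(a_0)$} if there are polynomially bounded vector-valued solutions of $L_j\bu_j=0$ and a radius $R'\in[3,R(a_0))$ with the following properties.
\begin{itemize}
\item[(N1)] $\bz=\bu_2-\bu_1$ decays exponentially with all derivatives, and both $\bz$ and $h$ vanish for $|x|\geq R(a_0)$.
\item[(N2)] For $R'<|x|<R(a_0)$, the function $\bu_1$ and its derivatives are bounded, and the $2$-jets of its components span the hyperplane $\{L_1u(x)=0\}$, uniformly in $x$.
\item[(N3)] $\bz\cdot\bu_1=\bz\cdot\pl_i\bu_1=0$ for $|x|>R'$ and all $i$.
\end{itemize}
If (N1) and (N2) hold, a gauge transformation of $L_2$ achieves (N3). Indeed, the vectors $\bu_1,\pl_i\bu_1$ are uniformly independent. Where $\bz$ is small, the implicit function theorem therefore gives $(c(x),\Psi(x))$ near $(1,x)$ such that $c\,\bu_2\circ\Psi-\bu_1$ is orthogonal to them. This applies after moving $R'$ towards $R(a_0)$. The pair $(c,\Psi)$ is trivial for $|x|\geq R(a_0)$ and exponentially close to trivial at infinity, and we cut it off in the region where it is $C^1$ close to trivial.

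\section{Carleman Estimates and Solvability}\label{carl}
In this section functions are real, all integrals and norms carry the factor $e^{-\varphi}$, and $P^*=e^\varphi Pe^{-\varphi}$, $Q^*=e^\varphi Qe^{-\varphi}$. Set
\[H_x=\begin{cases}1,&s_x\leq\frac12s_y^{1/4},\\ S^{1-\delta}/s_x,&\text{otherwise},\end{cases}\qquad\Lambda_x=|\nabla_x\varphi|+H_x^{1/2},\]
and define $H_y,\Lambda_y$ symmetrically. We prove two estimates.

\begin{proposition}\label{one}
Assume (H). For all $y\in M_1$ and $f\in C_0^\infty(M_2)$,
\[\|Pf\|^2+\int H_x(|\nabla f|^2+\Lambda_x^2f^2)\ls\|P^*f\|^2.\]
If $k<\infty$, this holds whenever $\|f\|+\|P^*f\|<\infty$. The same is true with the variables exchanged.
\end{proposition}

For $f=(f_1,f_2)$ on $M_2\times M_1$ put
\[\mc Q(f)=\|P^*f_1+Q^*f_2\|^2+\|Qf_1-Pf_2\|^2.\]
Let $w=S^{-2.1}$ where $d\leq S/2$, and $w=1$ elsewhere.

\begin{proposition}\label{two}
Assume (H). There is $S_*$, independent of $a,b,k$, such that if $k<\infty$ and $\|f\|+\mc Q(f)<\infty$, then
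\[\|Pf\|^2+\|Qf\|^2+\int w|f|^2\ls\mc Q(f)+\int_{S\leq S_*}|f|^2.\]
\end{proposition}

\subsection{Estimates in one variable}
Let $P=\Delta+q$ for any metric, possibly indefinite, and let $c_\varphi=|\nabla\varphi|^2-\Delta\varphi$. Then $P^*=P-2\nabla\varphi\cdot\nabla+c_\varphi$. Bochner's formula gives $[P,P^*]f=-4e^\varphi\dv(e^{-\varphi}\varphi''\nabla f)+(\Delta c_\varphi+2\nabla\varphi\cdot\nabla q)f$. Hence
\begin{equation}\label{comm}
\|P^*f\|^2-\|Pf\|^2=\int4\varphi''(\nabla f,\nabla f)+(\Delta c_\varphi+2\nabla\varphi\cdot\nabla q)f^2.
\end{equation}
In the next two lemmas the metric is Riemannian, with bounded geometry at the scale $s$.

\begin{lemma}\label{null}
Let $f\in C_0^\infty$. Let $H,m$ be positive functions and $e$ a unit vector field such that, within distance $c/m$ of the support of $f$,
\[|\varphi''|+|q|+s^{-2}+|\nabla\log H|^2+|\nabla\log m|^2+|\nabla e|^2\leq m^2.\]
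Put $\Lambda=|\nabla\varphi|+m$. Then, for every $\eta>0$,
\begin{align}
\int H|\nabla\varphi|^2f^2&\leq C\int H(|\nabla f|^2+m^2f^2),\label{n1}\\
\int H|\nabla f|^2&\leq C\int H(\Lambda^2f^2+\Lambda^{-2}|Pf|^2),\label{n2}\\
\int H\big(2|ef|^2-(1+\eta)|\nabla f|^2\big)&\leq C_\eta\int H(m^2f^2+\Lambda^{-2}|Pf|^2).\label{n3}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{n1}, integrate $\dv(Hf^2e^{-\varphi}\nabla\varphi)$. For \eqref{n2}, pair $Pf$ with $Hf$. Inserting a squared cutoff also gives the usual local form of \eqref{n2}.

For \eqref{n3} let $\eta$ be small and $\ell^{-1}=m/\eta+\eta|\nabla\varphi|$. Take a partition $\sum\chi_i^2=1$ on balls of radius $\ell$. On each ball, freeze $H$, $e$ and the metric, and replace $\varphi$ by its affine part. This causes relative errors $O(\eta)$. For $\zeta\in\mathbb C^n$ we have $2|\zeta_1|^2-|\zeta|^2\leq|\zeta\cdot\zeta|$. Plancherel's formula therefore gives, for $f_i=\chi_if$,
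\[2\|\pl_1f_i\|^2-\|\nabla f_i\|^2\leq\|\Delta_0f_i\|\,\|f_i\|,\qquad\|\nabla^2f_i\|\ls\|\Delta_0f_i\|+|\nabla\varphi|\,\|\nabla f_i\|.\]
The metric varies by $O(\ell/s)$ on the ball, and $\ell|\nabla\varphi|/s\leq\ell^{-1}$. So the second inequality yields $\|\Delta_0f_i\|\ls\|Pf\|+\ell^{-1}\|\nabla f\|+\ell^{-2}\|f\|$, with norms over the ball. After summation the total error is at most
\[C\int H\big(\eta|\nabla f|^2+\eta^{-1}\ell^{-2}f^2+\ell^2|Pf|^2\big).\]
Since $\eta^{-1}\ell^{-2}\ls\eta|\nabla\varphi|^2+\eta^{-3}m^2$, we conclude by \eqref{n1}.
\end{proof}

\begin{lemma}\label{scal}
In Lemma \ref{null} suppose in addition that $H\leq m^2$ and
\[\varphi''(Z,Z)\geq H(|Z|^2-(1+\theta)(e\cdot Z)^2),\qquad|\nabla^3\varphi|+|\nabla q|+s^{-2}\Lambda\leq\eta H\Lambda.\]
Assume one of the following, with $\eta$ small enough:
\begin{itemize}
\item[(I)] $m^2\leq C_0H$ and $\theta=\theta_0$, where $\theta_0=\theta_0(C_0)>0$ is small;
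\item[(II)] $m\leq\eta|\nabla\varphi|$ and $\theta=9/10$.
\end{itemize}
Then $\|Pf\|^2+\int H(|\nabla f|^2+\Lambda^2f^2)\ls\|P^*f\|^2$.
\end{lemma}
\begin{proof}
In \eqref{comm}, expand $\Delta|\nabla\varphi|^2$ and integrate $\Delta^2\varphi$ by parts once. The terms of order zero become $2\int|\varphi''|^2f^2\geq2\int H^2f^2$, up to an error $C\eta\int H(|\nabla f|^2+\Lambda^2f^2)$.

In case (II), \eqref{n3} bounds the Hessian term below by $c\int H|\nabla f|^2$, up to errors which are absorbed by \eqref{n1} and $\|Pf\|^2$.

In case (I) we have $\varphi''(Z,Z)\geq3\theta_0H(|Z|^2-\frac43(e\cdot Z)^2)$. Now \eqref{n3} gives $c\theta_0\int H|\nabla f|^2$ with errors $C\theta_0\int(H^2f^2+|Pf|^2)$. These are absorbed when $\theta_0$ is small, and \eqref{n1} finishes the proof.
\end{proof}

\noindent{\bf Proof of Proposition \ref{one}.}
We first check Lemma \ref{scal} on three overlapping zones of $\{s_x\geq s_*\}$, with $s_*$ large. We use \eqref{pert}, Lemma \ref{dist}, \eqref{Fconv} and \eqref{kappa}. Let $\tau=SF'(S^2/2)$, so that $S^{1-0}\ls\tau\ls S^{1+0}$.

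(a) Let $s_x\leq s_y^{1/2}$. Take $e=\nabla s/|\nabla s|$ and $H=\kappa'/(2\sigma)$. The Hessian of $\kappa$ is at least $2H(|Z|^2-(1+\delta)(e\cdot Z)^2)$. The rest of $\varphi$ is convex in $x$, except where $\sigma\asymp S^{1/4}$, and there its Hessian is $O(\tau/\sigma)=o(H)$. So the Hessian condition holds with $\theta=3\delta$. The third derivatives are $O(H)$ for $\sigma\leq S^{1/4}$. Beyond that they are $O(S^\delta H)$, while $\Lambda\geq S^{1/5}$.

Where $\sigma\leq3S^{1/4}$ or $\kappa'\geq\tau/4$, we are in case (I) with $C_0=C_0(n)$. We fix $\delta\leq\theta_0/3$. Where $\sigma\geq3S^{1/4}$ and $\kappa'\leq\tau/2$, we have $|\nabla_x\varphi|\asymp\tau$, and we are in case (II) with $m^2=C\tau/\sigma$.

(b) Let $\frac12s_y^{1/2}\leq s_x\leq\frac12s_y$. Take $e$ in the direction of $\nabla_xd$, and $H=cS^{1-0}/\sigma$ as given by \eqref{D3}. Then $\kappa_{xx}=o(H)$, $|\nabla_x\varphi|\asymp\tau$ and $|\nabla_x^3\varphi|\ls S^{+0}H$. This is case (II).

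(c) Let $s_x\geq s_y/4$. The derivatives of the cutoffs and of $\kappa$ contribute $O(S^{-1/2})$ to $\varphi_{xx}$. So $\varphi_{xx}\asymp F'(\rho)\tg$, and we take $H=cF'(\rho)$. If $d\leq S/2$, the third derivatives are at most $C(n)\eps H/(1+d)+O(H/S)$. Otherwise they are $O(S^{+0})$, while $\Lambda\asymp\tau$. This is case (I).

The zones are patched with cutoffs of gradient $O(1/s)$. The commutators are absorbed because $s^{-2}=o(H)$. With the interior elliptic estimate we obtain the Proposition, up to an additional term $\int_{s\leq2s_*}f^2$ on the right.

Suppose that this term cannot be removed. Take a normalized sequence of counterexamples. After passing to a subsequence and subtracting constants from the weights, the operators and weights converge on each set $\{s\leq R\}$. The limit weight is at least $s-C$; it is $s^p$ if $s_y\to\infty$. The functions $e^{-\varphi}f$ converge to a nonzero solution $u$ of the limit equation, with $e^{s/4}u$ square integrable. If the limit of $\omega$ is finite everywhere, this contradicts (A3). Otherwise we get a solution of $L_2$ which vanishes to infinite order on the sphere $|x|=R(a)$, contradicting unique continuation.

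Finally, if $k<\infty$, then $|\nabla_x\varphi|=O(s_x)$ at infinity. Cutting off by $\chi(s/R)$ and using the local elliptic estimate extends the inequality as stated. \hfill$\square$

\subsection{Estimates on the product}
We use the metric $\tg_2\oplus\tg_1$. Expanding the squares gives
\begin{equation}\label{expand}
\mc Q(f)=\|P^*f_1\|^2+\|Q^*f_2\|^2+\|Qf_1\|^2+\|Pf_2\|^2+2\jb{[Q,P^*]f_1,f_2}.
\end{equation}
With $D=\nabla-\nabla\varphi$, a direct computation and integration by parts in $y$ give
\begin{equation}\label{mixed}
\begin{split}
\jb{[Q,P^*]f_1,f_2}=\int&4\varphi_{xy}(D_xf_1,D_yf_2)-2|\varphi_{xy}|^2f_1f_2+2f_2\nabla_x\Delta_y\varphi\cdot D_xf_1\\
&+\nabla_y\Delta_x\varphi\cdot(f_1D_yf_2-f_2\nabla_yf_1).
\end{split}
\end{equation}
Cover the set where $S$ is large by
\[\Omega_1=\{\sigma<4S^{0.9}\},\quad\Omega_2=\{\sigma>S^{0.9},\ d>S^{0.9}\},\quad\Omega_3=\{d<4S^{0.9}\},\]
and put
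\[\mc N(f)=\|Pf\|^2+\|Qf\|^2+\int w|f|^2+\int_{\Omega_2}S^{-1/4}(|\nabla f|^2+|\nabla\varphi|^2|f|^2).\]
In the next three lemmas $f$ is smooth and compactly supported where $S$ is sufficiently large. The symbol $o(1)$ refers to $S\to\infty$. Where smoothness matters, $S$ is replaced by $s_x+s_y$.

\begin{lemma}\label{om1}
If $f$ is supported in $\Omega_1$, then $\mc N(f)\ls\mc Q(f)$.
\end{lemma}
\begin{proof}
By symmetry let $\sigma=s_x$. Apply Proposition \ref{one} to the first two terms of \eqref{expand}. The mixed derivatives of $\varphi$ vanish for $\sigma\leq S^{1/4}$. Elsewhere, Lemma \ref{dist} gives
\[|\varphi_{xy}|+|\varphi_{xyy}|\ls S^\delta,\qquad|\varphi_{xxy}|\ls S^\delta(S/\sigma)^{1/2}.\]
We have $(H_xH_y)^{1/2}=S^{-\delta}(S/\sigma)^{1/2}$ and $S/\sigma\gs S^{0.1}$. So $|\varphi_{xy}|$, $|\varphi_{xy}|^2$, $|\varphi_{xyy}|$ and $H_x^{-1/2}|\varphi_{xxy}|$ are all $o((H_xH_y)^{1/2})$. Also, by \eqref{n2},
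\[\int_{\sigma\geq S^{1/4}}H_x^2\Lambda_y^{-2}|\nabla_yf_1|^2\ls\int H_x^2f_1^2+\|Qf_1\|^2.\]
Thus \eqref{mixed} is absorbed. We have $H_x\Lambda_x^2,H_y\Lambda_y^2\gs1$. Where $\sigma\asymp S^{0.9}$ we have $\Lambda_x\asymp\Lambda_y$, so \eqref{n2} controls the remaining derivatives in $\mc N$.
\end{proof}

\begin{lemma}\label{om2}
If $f$ is supported in $\Omega_2$, then $\mc N(f)\ls\mc Q(f)$.
\end{lemma}
\begin{proof}
Here $\varphi=F(\rho)$ and $|\varphi''|+|\nabla^3\varphi|\leq S^{1/8}$. Both partial gradients of $\varphi$ have size $\tau=F'(\rho)d\geq S^{7/8}$. Apply \eqref{comm} with $-\varphi$ to $e^{-\varphi}f_i$, and use \eqref{expand} and \eqref{mixed}. With $Z=(D_xf_1,D_yf_2)$ we get
\[\mc Q(f)=\|Pf\|^2+\|Qf\|^2+4\int\varphi''(Z,Z)+O\Big(\int S^{1/4}|f|(|\nabla f|+\tau|f|)\Big).\]
By \eqref{D1}, \eqref{Fconv} and \eqref{pert},
\[\varphi''(Z,Z)\geq S^{-1/4}(|\nabla_x^\perp f_1|^2+|\nabla_y^\perp f_2|^2)-S^{-1}|Z|^2,\]
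where $\perp$ means orthogonal to the partial gradient of $\varphi$. Apply Lemma \ref{null} in each variable, with $H=S^{-1/4}$, $m^2=CS^{1/8}$ and $e$ along that gradient. By \eqref{n3} and \eqref{n1} we control $\int S^{-1/4}\tau^2|f|^2$, and then by \eqref{n2} we control $\int S^{-1/4}|\nabla f|^2$. These absorb all the errors.
\end{proof}

Near the diagonal there is no large parameter, and the terms of lower order must be computed exactly.

\begin{lemma}\label{om3}
If $f$ is supported in $\Omega_3$, then $\mc N(f)\ls\mc Q(f)$.
\end{lemma}
\begin{proof}
Here $\sigma\asymp S$ and $\varphi=F(\rho)$. Write $r=\jb d\ls S^{0.9}$ and $F'=F'(\rho)$, so that $F'r^2\geq c$. Let $\Gamma_\pm=\frac12\mathrm{diag}(I,\pm I)$ on the product, and put
\[P_\pm=\tfrac12(P\pm Q)=\Delta_\pm+q_\pm,\qquad\Delta_\pm=\dv\Gamma_\pm\nabla,\qquad f_\pm=f_1\pm f_2.\]
Then $\mc Q(f)=\|P_+^*f_++P_-^*f_-\|^2+\|P_+f_--P_-f_+\|^2$. Set
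\[Z_\pm=\Gamma_\pm\nabla f_\pm,\qquad c_\pm=\Gamma_\pm\nabla\varphi\cdot\nabla\varphi-\Delta_\pm\varphi.\]
The metrics $\Gamma_\pm^{-1}$ have the Levi-Civita connection of the product. Hence \eqref{comm} gives
\begin{equation}\label{center}
\begin{split}
\mc Q(f)={}&\sum_{i,j=\pm}\|P_if_j\|^2+2\jb{[P_+,P_-^*]f_-,f_+}\\
&+\sum_\pm\int4\varphi''(Z_\pm,Z_\pm)+(\Delta_\pm c_\pm+2\Gamma_\pm\nabla\varphi\cdot\nabla q_\pm)f_\pm^2.
\end{split}
\end{equation}

\emph{Terms of order zero.} At a given pair use $\tg$-normal coordinates centred at $y$, with $\bar x=(x+y)/2$ and $v=x-y$. Say that a quantity is $\mc O(m)$ if its derivatives $\pl_{\bar x}^i\pl_v^j$, $i+j\leq2$, are $O(mS^{-i}r^{-j})$. For $\tg$ we have $|\nabla_x\rho|^2=|\nabla_y\rho|^2=2\rho$, and $\rho_{xx}-\tg$ and $\rho_{yy}-\tg$ vanish to second order on the diagonal. By scaling and \eqref{pert}, each of
\[\Gamma_+\nabla\rho\cdot\nabla\rho-2\rho,\quad\Gamma_-\nabla\rho\cdot\nabla\rho,\quad\Delta_+\rho-n,\quad\Delta_-\rho,\quad\rho_{xx}-\tg_2,\quad\rho_{yy}-\tg_1\]
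is $\mc O(r^2S^{-2})$. Therefore $c_-$ and $c_+-2\rho(F'^2-F'')+nF'$ are $\mc O(r^2S^{-2+0})$. At the given pair,
\[\Delta_-=\pl_{\bar x}\cdot\pl_v+O(r^2S^{-2})\pl^2+O(rS^{-2})\pl.\]
It follows that
\[\Delta_+c_+\geq(2n-C(n)\eps-o(1))F'^2,\qquad|\Delta_-c_-|\ls rS^{-3+0}.\]
For both signs,
\[4\Gamma_\pm\nabla\varphi\cdot\nabla q_\pm=F'(\nabla_x\rho\cdot\nabla\tilde q_2+\nabla_y\rho\cdot\nabla\tilde q_1)=O(r^2S^{-2.1}),\]
by \eqref{pert} and because the two gradients of $\rho$ are opposite.

\emph{The mixed term.} Let $\mc Z$ be the vector field $\Gamma_-\nabla\rho$, so that $P_-^*=P_--2F'\mc Z+c_-$. The off-diagonal blocks of $\nabla\mc Z$ are antisymmetric. Hence
\[[\Delta_+,\mc Z]=\tfrac12(\rho_{xx}\cdot\nabla_x^2-\rho_{yy}\cdot\nabla_y^2)+O(rS^{-2})\nabla=\Delta_-+\dv\mc E\nabla+O(rS^{-2})\nabla,\]
where $\mc E=\mc O(r^2S^{-2})$. Also $[P_+,P_-]=0$ and $|q_-|+|\mc Zq_+|\ls rS^{-7/6}$. Thus
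\[[P_+,P_-^*]=-2F'P_--2[\Delta_+,F']\mc Z+\mc R,\]
where, after one integration by parts,
\[|\jb{\mc Rf_-,f_+}|\ls\int S^{-1.05}\,r\,(|\nabla f_-|+r|f_-|)(|\nabla f_+|+r|f_+|).\]
Let $\pl f_\pm=(Z_\pm)_x-(Z_\pm)_y$. Then $|\mc Zf_-|\leq d\,|\pl f_-|$ by \eqref{D1}. Integrating by parts once more,
\[|\jb{[\Delta_+,F']\mc Zf_-,f_+}|\leq C(n)\eps\int F'|\pl f_-|(|\nabla f_+|+F'r|f_+|).\]

\emph{Positivity.} Since $n\geq3$, the quadratic form $\xi^2-4\xi\zeta+(2n-1)\zeta^2$ is positive definite. Apply it with $\xi=P_-f_-$ and $\zeta=F'f_+$. By \eqref{center} and \eqref{Fconv}, $\mc Q(f)$ is at least $c(n)\mc I$, where
\[\mc I=\sum_{i,j}\|P_if_j\|^2+\int F'^2f_+^2+\sum_\pm\int F'\rho''(Z_\pm,Z_\pm)\]
and $\rho''$ is the Hessian for $\tg$. This holds up to the two mixed errors just estimated and up to $C\int(r^2S^{-2.1}f_-^2+rS^{-3+0}|\nabla f|^2)$. All of these are absorbed, and the Lemma follows, once we show that
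\begin{align}
\int F'(|\nabla f_+|^2+F'^2r^2f_+^2+|\pl f_-|^2)&\leq C(n)\mc I,\label{plus}\\
\int F'r^2S^{-2-0}(|\nabla f_-|^2+F'^2r^2f_-^2)&\ls\mc I.\label{minus}
\end{align}

By \eqref{D1}, $\mc I$ controls $\int F'|\pl f_\pm|^2$. Integrating $\dv(F'f_+^2e^{-\varphi}\Gamma_+\nabla\varphi)$ then controls $\int F'^3d^2f_+^2$, and \eqref{n2} gives \eqref{plus}.

For \eqref{minus} we need a Hardy inequality. Let $Y_y=\nabla s/s$, and let $Y_x$ be its parallel transport to $x$. The field $Y=(Y_x,Y_y)$ satisfies
\[Y\rho=0,\qquad\dv Y\geq(n-2)s_y^{-2}-CrS^{-3},\qquad|Yf_-|\ls S^{-1}|\pl f_-|+S^{-3}|\nabla f_-|.\]
Integrating $\dv(F'f_-^2e^{-\varphi}Y)$ gives
\begin{equation}\label{hardy}
\int F'S^{-2}f_-^2\ls\mc I+\int F'S^{-4}|\nabla f_-|^2.
\end{equation}
Now let $H=F'r^2S^{-2-0}$ and $m^2=CF'$. By \eqref{D1}, $\mc I$ controls $\int_{d\geq1}H|Z_-^\perp|^2$. In each variable apply \eqref{n3} and \eqref{n1} to $(1-\chi(d))f_-$, with $e$ along $\nabla d$, and apply \eqref{n2} on $d\leq2$. This proves \eqref{minus} up to the term $\int HF'f_-^2$. Where $r$ is large that term is absorbed by the left side. Where $r$ is bounded it is controlled by \eqref{hardy}.
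\end{proof}

\noindent{\bf Proof of Proposition \ref{two}.}
Take a partition of unity subordinate to the $\Omega_i$. Its derivatives are supported in $\Omega_2$ and are $O(S^{-0.9})$, so the commutators are absorbed by the last term of $\mc N$. On the set where $S$ is bounded we use ellipticity of the system in $\mc Q$, whose symbol has determinant $\pm(|\xi_x|^4+|\xi_y|^4)$. This proves the estimate for compactly supported $f\in H^2$.

In general $f\in H^2_{\rm loc}$. Apply the estimate to $f_R=\chi(s_x/R)^2\chi(s_y/R)^2f$. Where the first cutoff varies we have $|\nabla_x\varphi|\leq C_kR$, and similarly for the second. By the local form of \eqref{n2}, the commutators have norm at most
\[C_k\|f\|_{L^2(S\geq R/2)}+o(1)(\|Pf_R\|+\|Qf_R\|).\]
Let $R\to\infty$. \hfill$\square$

\section{Scattering on Manifolds with a Euclidean End}\label{scat}
In this section $L_j=\Delta_{g_j}+\lambda^2-V_j$ are as in Theorem \ref{main}. We prove the following.

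\begin{proposition}\label{start}
After a dilation, and a gauge transformation of $L_2$ which is exponentially close to trivial, the operators satisfy (A1)--(A3) and are normalized at $R(0)=\infty$. Moreover \eqref{int} has a solution $\alpha_0$ such that, for some $c>0$,
\begin{equation}\label{T}
\exp\big(c\jb X^{1/4}|v|^2+c\jb X\big)\,\alpha_0\in L^2(M_2\times M_1).
\end{equation}
\end{proposition}

We use three standard facts about such an operator $L$; see \cite{Mel} and \cite[Theorem 17.2.8]{H3}.
\begin{itemize}
\item[(S1)] A square integrable solution defined near infinity vanishes near infinity. In particular (A3) holds.
\item[(S2)] For $\theta\in\mathbb S^{n-1}$ there is a solution
\[u^\theta=e^{i\lambda\theta\cdot x}+e^{i\lambda|x|}|x|^{-\frac{n-1}2}\big(\mathfrak a(x/|x|,\theta)+O(|x|^{-1})\big).\]
The expansion may be differentiated, and $\mc S_{g,V}(\lambda)$ determines $\mathfrak a$.
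\item[(S3)] If $f$ decays exponentially, or is a compactly supported distribution, then $Lu=f$ has a unique outgoing solution. Its far field in the direction $-\theta$ is a fixed nonzero multiple of $\int fu^\theta$.
\end{itemize}
For $\xi\in\R^n$ let $\mc H_{\xi,t}$ be the space with norm $\|u\|_{\xi,t}=\|e^{\xi\cdot x+t\jb x}u\|_{L^2}$. Let $\mc U_{\xi,t}$ be the space of solutions of $Lu=0$ in its dual $\mc H_{-\xi,-t}$.

\begin{lemma}\label{PW}
Let $0<t'<t$. Suppose that $u\in\mc H_{\xi,t_0}$ for some $t_0>0$, or that $\xi=0$ and $u\in L^2$. If $Lu\in\mc H_{\xi,t}$, then $\|u\|_{\xi,t'}\leq C_\xi\|Lu\|_{\xi,t}$. For $u\in C_0^\infty$ and large $|\xi|$ one can take $C_\xi=e^{C|\xi|^{3/2}}$.
\end{lemma}
\begin{proof}
First let $L=\Delta_0+\lambda^2$ on $\R^n$. The Fourier transform of $Lu$ is holomorphic in the tube $|\mathrm{Im}\,\zeta-\xi|<t$. It vanishes on an open subset, or on the real part, of the smooth quadric $\Sigma=\{\zeta\cdot\zeta=\lambda^2\}$. The map $\mathrm{Im}:\Sigma\to\R^n$ is proper and onto, and its fibres are connected since $n\geq3$. So the part of $\Sigma$ in the tube is connected, and the transform vanishes on all of it. This part is compact in each smaller closed tube. Division by $\lambda^2-\zeta\cdot\zeta$ and the Paley--Wiener theorem give the estimate.

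In general, apply this to $u$ cut off to the end. By elliptic regularity each application improves the rate by $\gamma/2$, until $t'$ is reached. We get the estimate with an extra term $\|u\|_{\xi,t'-\gamma/2}$. If $Lu=0$, every rate is reached, so $u\in L^2$ and $u=0$. The extra term is therefore removed by compactness.

For large $\tau=|\xi|$ use Lemma \ref{scal} on $(M,g)$ with $s=\jb x$. Let $t'<t''<t$, $R=\tau^{1/4}$, and
\[\varphi/2=(1-\chi(s/R))(\xi\cdot x+t''s)+\kappa(s),\qquad\kappa(0)=0,\quad\kappa'(s)=\tau\Theta_1(s/R).\]
Here $\Theta_1>0$ is fixed and equals $C_1z^4$ for $z\leq2$. The constant $C_1$ is so large that $\kappa$ dominates the derivatives of the cutoff. We require $z\Theta_1'/\Theta_1\in[-\theta_0/3,4]$ until $\Theta_1$ has fallen to $1/8$. After that, $z\Theta_1'/\Theta_1$ decreases to its final value $-4/5$.

Take $e$ radial, and $H$ comparable to $(\kappa'+t'')/s$. Case (I) applies from a fixed radius up to the point where $\Theta_1$ has fallen to $1/8$. Case (II) applies beyond the point where it has fallen to $1/2$. The compact part is removed as in the proof of Proposition \ref{one}, the limit weight being a multiple of $s^5$. Finally,
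\[0\leq\kappa\ls\tau^{6/5}s^{1/5},\qquad\text{so}\qquad\kappa\leq(t-t'')s+C\tau^{3/2}.\]
Since $H\Lambda^2\gs1/s$, the stated bound follows.
\end{proof}

The annihilator of $\mc U_{\xi,t}$ in $\mc H_{\xi,t}$ is the closure of $LC_0^\infty$. Thus
\begin{equation}\label{solve}
f\in\mc H_{\xi,t},\ f\perp\mc U_{\xi,t}\quad\Longrightarrow\quad f=Lu\ \text{ with }\ \|u\|_{\xi,t/2}\leq C_\xi\|f\|_{\xi,t}.
\end{equation}

\begin{lemma}\label{orth}
Let $t>0$ be small compared with $\gamma$. Then $\int u_2Wu_1=0$ for all $\xi\in\R^n$, $u_1\in\mc U_{-\xi,t}(L_1)$ and $u_2\in\mc U_{\xi,t}(L_2)$.
\end{lemma}
\begin{proof}
Suppose that $f\in\mc H_{\xi,2t}$ annihilates $\mc U_{\xi,t/2}$. By \eqref{solve} and Lemma \ref{PW}, $f=Lu$ with $u\in\mc H_{\xi,3t/2}$. So $f$ annihilates $\mc U_{\xi,t}$. Thus $\mc U_{\xi,t/2}$ is dense in $\mc U_{\xi,t}$ for the norm of $\mc H_{-\xi,-2t}$. In the same way, using (S3), the $u^\theta$ span a dense subspace of $\mc U_{0,t}$. The form $\int u_2Wu_1$ is continuous on solutions for these norms.

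By (S2) and Lemma \ref{PW}, $\mc Ju_1^\theta-u_2^\theta$ decays exponentially. Since $Wu_1^\theta=L_2(\mc Ju_1^\theta-u_2^\theta)$, the form vanishes on plane waves, and hence for $\xi=0$. If $|\xi'-\xi|\leq t/2$, then $\mc U_{\pm\xi',t/2}\subset\mc U_{\pm\xi,t}$. So density carries the statement from $\xi$ to $\xi'$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{start}.}
The $2$-jets of finitely many functions $e^{i\lambda\theta\cdot x}$ span the hyperplane defined by the Helmholtz equation. Let $\bu_j$ consist of the real and imaginary parts of the corresponding $u_j^\theta$. Then (N1) and (N2) hold, and we arrange (N3) as in Section \ref{inter}. This may decrease $\gamma$, but does not change $\mathfrak a$. A dilation, which changes $\lambda$, then gives (A1) and (A2).

Take $\omega=\omega_0$. Write $\mc X_{\xi,t}=\mc H_{\xi,t}(M_2)\otimes\mc H_{-\xi,t}(M_1)$, and let $\xi$ range over a lattice whose mesh is much smaller than $t$. All norms in the next two paragraphs are $O(e^{C|\xi|^{3/2}})$.

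The kernel $\mu$ lies in $\mc X_{\xi,t}$, and by Lemma \ref{orth} it annihilates $\mc U_{\xi,t}\otimes\mc U_{-\xi,t}$. Project orthogonally in $x$ onto the annihilator of $\mc U_{\xi,t}$. The remainder annihilates $\mc U_{-\xi,t}$ in $y$. Applying \eqref{solve} to the two pieces gives a solution $\alpha_\xi\in\mc X_{\xi,t/2}$.

Let $|\xi'-\xi|\leq t/50$ and $(A,B)=\alpha_{\xi'}-\alpha_\xi\in\mc X_{\xi,t/4}$. For $u\in\mc U_{\xi,t/8}(L_2)$, the function $\int B(x,\cdot)u(x)$ solves $L_1$ and lies in $\mc H_{-\xi,t/4}$, so it is zero. By \eqref{solve}, $B=-L_{2,x}K$ with $K=K_{\xi'\xi}\in\mc X_{\xi,t/16}$. Then $L_{2,x}(A-L_{1,y}K)=0$. Testing in $y$ and using Lemma \ref{PW}, we get $\alpha_{\xi'}-\alpha_\xi=\mc DK_{\xi'\xi}$. By ellipticity the first two derivatives of $K$ satisfy the same bound. By uniqueness, $K_{\xi''\xi}=K_{\xi''\xi'}+K_{\xi'\xi}$.

We now let the frequency depend on the point. Put $\Xi=\jb X^{1/4}v$. Let $\chi_\xi$ be the pullback by $\Xi$ of a lattice partition of unity, supported in $|\Xi-\xi|<t/100$. On that set define
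\[\alpha_0=\alpha_\xi+\mc D\sum_{\xi'}\chi_{\xi'}K_{\xi'\xi}.\]
By the cocycle identity these definitions agree on overlaps and give a global solution, which from now on is the meaning of $\alpha_0$. On the same set,
\[\xi\cdot v\geq\jb X^{1/4}|v|^2-t|v|/100,\qquad|\Xi|^{8/5}\leq\jb X^{1/4}|v|^2+\jb X.\]
Since $3/2<8/5$, summation over $\xi$ proves \eqref{T}. \hfill$\square$

\section{Identifiability at Infinity}\label{inf}
\begin{proposition}\label{rigid}
Let $L_1,L_2$ satisfy (A1)--(A3) and be normalized at $R(a_0)$. Assume one of the following:
\begin{itemize}
\item[(i)] $a_0=0$, $g_1-g_0$ decays exponentially with all derivatives, and \eqref{int} has a solution $\alpha_0$ satisfying \eqref{T};
\item[(ii)] $a_0=1$, and \eqref{int} has a compactly supported solution $\alpha_0$.
\end{itemize}
Then $L_1=L_2$ on $|x|\geq R(a)$ for some $a>a_0$.
\end{proposition}

We divide the proof into three lemmas. Let $\omega_*=\omega_{a_0,0}$. Fix $C_*$ so that (H) holds on $|x|<R(a_0)$ with $2\omega_*$ in place of $\omega$. This is possible because $h$ decays exponentially in case (i), and vanishes to infinite order at $R(1)$ in case (ii).

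Besides (H) we shall propagate the following qualitative property of $a,b$.
\begin{itemize}
\item[(P)] There is a solution $\alpha'=\alpha_0+\mc DK'$ such that $\jb X^Ne^\rho\alpha'\in L^2$ for all $N$. In case (i) we require $\exp(N\rho_0^{1-\eps})K'(\cdot,y)\in L^2$ for all $N$ and almost all $y$. In case (ii) we require $K'=0$.
\end{itemize}
In case (ii) it always holds. In case (i) it holds for $b=a$ with $K'=0$, since $\rho_0\ls\jb X^{1/5}|v|^2$.

\begin{lemma}\label{unif}
There are $a_1>a_0$, $b_1>0$, $k_1$ and $C_1$ with the following property. Suppose that $a_0<a\leq a_1$, $b\leq\min(a,b_1)$, and that (H) and (P) hold. Then for $2k_1\leq k<\infty$ there is a solution $\alpha_k=\alpha_0+\mc DK_k$ with
\[\|w^{1/2}\alpha_k\|_\varphi\leq C_1,\qquad\bu_2=(\mc J-\bA_k)\bu_1.\]
\end{lemma}
\begin{proof}
Since $k<\infty$, we have $\|\alpha'\|_\varphi<\infty$. Let $\alpha=\alpha_k$ be the component of $\alpha'$ orthogonal to $\mc DC_0^\infty$. By Proposition \ref{one} and ellipticity, $\alpha=\alpha'+\mc DK''$ with $K''\in H^2_{\rm loc}$ and $\|S^{-\delta}K''\|_\varphi<\infty$. Put $K=K_k=K'+K''$.

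The function $\bu_2-(\mc J-\bA')\bu_1$ is a rapidly decaying solution of $L_2$, so it vanishes by (A3). Adding an element of the closure of $\mc DC_0^\infty$ does not change $\bA'\bu_1$. This proves the second assertion.

In rescaled terms, $f=e^\varphi\alpha$ satisfies $P^*f_1+Q^*f_2=e^\varphi\mu$. Orthogonality says that $Qf_1-Pf_2=0$. So Proposition \ref{two} and \eqref{mu} give
\begin{equation}\label{almost}
\|w^{1/2}\alpha\|_\varphi\ls1+\|1_{S\leq S_*}\alpha\|_\varphi.
\end{equation}
It remains to remove the last term. Let $S_1$ be large. Below, constants in $\ls$ do not depend on $S_1$.

\emph{A crude bound for $K$.} We compare $\varphi$ with a fixed weight for which $\alpha_0$ has finite norm. Choose $k_1$ so that $F_\infty-F_{k_1}\leq1$ on $[0,50S_1^2]$. Then choose $S_2\geq(8S_1)^4$ so that $F_{2k_1}(t)-F_{k_1}(t)\geq t^{1/2}$ for $t\geq S_2^2/8$. Let $\omega^\flat=\omega_0$ in case (i) and $\omega^\flat=\omega_{1,b_1}$ in case (ii). Then $\omega^\flat\leq\omega$, and $\omega^\flat$ satisfies (H). Let $\varphi^\flat$ be the weight built from $\omega^\flat$ and $k_1$.

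As $(a,b)\to(a_0,0)$, the metrics converge on the region $s\leq2S_2$. So if $a_1-a_0$ and $b_1$ are small, then
\[|\varphi-\varphi^\flat|\leq2\ \text{ for }S\leq4S_1,\qquad e^{\varphi^\flat}(\omega_x/\omega_x^\flat)^2\ls e^\varphi\ \text{ for }s_y\leq4S_1.\]
For $s_x\geq S_2$, the second inequality follows from the separated form of the weights and the choice of $S_2$.

By (P) and the bound on $K''$, the function $K(\cdot,y)$ has finite norm for $\varphi^\flat$. Apply Proposition \ref{one} with this weight to the equation $L_{2,x}K=B_0-B$, and integrate over $s_y\leq4S_1$, where $w\gs S_1^{-2.1}$. Adding the local elliptic estimate, we obtain
\begin{equation}\label{crude}
\|1_{S\leq2S_1}(|K|+|\nabla K|)\|_\varphi\ls S_1^{10}\|w^{1/2}\alpha\|_\varphi+C(S_1).
\end{equation}

\emph{Localization.} Let $\psi=(S_\#+s_x+s_y)^{-100}\chi(s_x/S_1)^2\chi(s_y/S_1)^2$, and put
\[\mc C=\|[\mc D,\psi]K\|_\varphi+\|\psi^{-1}[\mc D,\psi^2]K\|_\varphi.\]
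Since $\alpha\perp\mc D(\psi^2K)$ and $\mc DK=\alpha-\alpha_0$,
\[\|\psi\alpha\|_\varphi\leq\|\psi\alpha_0\|_\varphi+\mc C,\qquad\|\mc D(\psi K)\|_\varphi\leq2\|\psi\alpha_0\|_\varphi+2\mc C.\]
A derivative of the first factor of $\psi$ gains $(S_\#+S)^{-1}$. Proposition \ref{one}, applied in both variables to $\psi K$, loses at most $S^\delta$. Therefore
\[\mc C\ls S_\#^{-1/2}\|\mc D(\psi K)\|_\varphi+S_1^{-100}\|1_{S\leq2S_1}(|K|+|\nabla K|)\|_\varphi.\]
Fix $S_\#$ large, independently of $S_1$. By \eqref{crude},
\[\|1_{S\leq S_*}\alpha\|_\varphi\ls\|\psi\alpha\|_\varphi\ls C(S_1)+S_1^{-90}\|w^{1/2}\alpha\|_\varphi.\]
Taking $S_1$ large and using \eqref{almost} completes the proof.
\end{proof}

We decrease $a_1$, if necessary, so that $R(a_1)>R'$.

\begin{lemma}\label{improve}
Under the hypotheses of Lemma \ref{unif},
\[\sum_{|\nu|\leq4}|\pl^\nu h|\leq C_2\,\omega^{-n/2-3/4}\jb x^{-3n},\]
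with $C_2$ independent of $a$ and $b$.
\end{lemma}
\begin{proof}
Since $\omega$ is uniformly bounded on a fixed neighbourhood of $\{|x|\leq R'\}$, we need only consider $R'<|x|<R(a_0)$. There $\bz=-G_\omega W\bu_1-A_k\bu_1$. By (H), the first term is $O(\omega^{-2-(n+1)/2}\jb x^{-2n})$.

Take the scalar product with $\bz(x)$. By (N3), the function $U(y)=\bz(x)\cdot\bu_1(y)$ vanishes to second order at $y=x$. For $d\leq s_x/2$ we thus have
\[|U(y)|\ls|\bz(x)|\,d^2\omega_x^{-2},\qquad\omega_y\asymp\omega_x.\]
For $d\geq s_x/2$ we have $\varphi\geq S-C$, while $U/|\bz(x)|$, the conformal factors and the volumes are polynomially bounded in $S$. Hence
\[\int w^{-1}e^{-\varphi}(\omega_x/\omega_y)^{n-2}U^2\,dV_{\tg_1}(y)\ls s_x^{2.1}\omega_x^{-4}|\bz(x)|^2.\]
The Cauchy--Schwarz inequality, Lemma \ref{unif} and $s\ls\omega\jb x$ now give
\[\int_{|x|>R'}\omega^{n+1.9}\jb x^{-2.1}|\bz|^2\,dx\ls1.\]
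On Euclidean balls of radius $c\,\omega^{-\eps}$ the factor $\omega$ is essentially constant. On each such ball, interpolate between the last bound and the exponential bounds (N1) for a fixed large number of derivatives. This gives
\begin{equation}\label{zsmall}
|\pl^\nu\bz|\ls\omega^{-n/2-3/4}\jb x^{-4n},\qquad|\nu|\leq7.
\end{equation}

Write $\mc L_j=|g_j|^{1/2}L_j=\pl\cdot\gamma_j\pl+|g_j|^{1/2}q_j$, where $\gamma_j=|g_j|^{1/2}g_j^{-1}$. We have $\mc L_2\bu_1=-\mc L_2\bz$. By (N2), $\mc L_2=\vartheta\mc L_1+\mc E$ for a function $\vartheta$, where five derivatives of the coefficients of $\mc E$ satisfy the bound in \eqref{zsmall}. Comparing the first order coefficients with the divergence of the second order ones shows that $\gamma_1\nabla\vartheta$ satisfies this bound as well. Now $\vartheta\to1$ at infinity, and $\omega$ increases along rays. Integrating from infinity bounds $\vartheta-1$. Since $\gamma_j$ determines $g_j$ smoothly for $n\geq3$, the Lemma follows.
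\end{proof}

\begin{lemma}\label{next}
Under the hypotheses of Lemma \ref{unif}, property (P) holds for $a$ and the successor $b'$.
\end{lemma}
\begin{proof}
Only case (i) needs proof. Here constants may depend on $a,b$, all conformal factors are polynomially bounded, and bounds on kernels are meant in $L^2$.

Let $k\to\infty$ in Lemma \ref{unif}. A weak limit $\alpha_\infty$ is bounded by $\jb X^Ce^{-c\rho^{1+\eps}}$. Fix $j<\infty$. Once $k/j$ is large, the weight built from $\omega_0$ and $F_j$ is at most $\varphi/2+C$. Applying Proposition \ref{one} with that weight to $K_k$ and passing to the limit gives $\alpha_\infty=\alpha_0+\mc DK$. Here $K$ and its first two derivatives are bounded by $C_N\jb X^C\exp(-N\rho_0^{1-\eps})$ for every $N$.

The solution $\alpha_\infty$ decays well away from the diagonal, and $\alpha_0$ decays along it. We shall join them. For large $|y|$ put
\[\rho_1=\jb y^{1/50},\qquad r_1=\rho_1^{1/2}/\omega(y),\]
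and let $N$ be a half-integer nearest to $\rho_1^{1+\eps/2}$. Then $\jb y^{-C}\leq r_1\ll1$, and $\rho\asymp\rho_1|v|^2/r_1^2$ for $|v|\leq2$. We use the classical estimate
\[N\,\big\||v|^{N-n/2}u\big\|_{L^2}\leq C\,\big\||v|^{N+2-n/2}\Delta_0u\big\|_{L^2},\qquad u\in C_0^\infty(\R^n\setminus0),\]
which follows from the Mellin transform and spherical harmonics. Apply it to $K(\cdot,y)$ multiplied by a cutoff which is supported in $r_1\leq|v|\leq2$ and equals $1$ on $2r_1\leq|v|\leq1$. The potential $q_2$ is absorbed. Normalize the weight to $(|v|/r_1)^N$. Up to powers of $\jb y$, the right side consists of three kinds of terms.
\begin{itemize}
\item The outer cutoff, $B_0$ and $(\Delta_{g_2}-\Delta_0)K$ contribute $(2/r_1)^N\exp(-c\jb y^{1/6})=O(1)$.
\item $B_\infty$ contributes $\sup_{|v|\geq r_1}(|v|/r_1)^Ne^{-c\rho^{1+\eps}}=O(1)$.
\item The inner cutoff contributes $O(2^N)$.
\end{itemize}
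Hence $K=O(2^{-N/2})$ on $4r_1\leq|v|\leq1$. By ellipticity, $K$ and $\nabla K$ are $O(2^{-N/3})$ on $8r_1\leq|v|\leq16r_1$.

Let $\psi=\chi(|v|/8r_1)$, cut off to large $|y|$. Put $K'=(1-\psi)K$ and $\alpha'=\alpha_0+\mc DK'$. For large $y$ we have $\alpha'=\alpha_0$ on $|v|\leq8r_1$. So $\alpha'=O(2^{-N/4})$ on all of $|v|\leq16r_1$. On that set, \eqref{succ} gives $\rho_{a,b'}\ls\rho_1\jb y^{\eps/250}=o(N)$.

Elsewhere, outside a compact set, $\alpha'=\alpha_\infty$ and $\rho\gs\jb X^{1/50}$. There $\rho_{a,b'}=o(\rho^{1+\eps})$ by \eqref{succ}. The change from $G_{\omega_{a,b}}$ to $G_{\omega_{a,b'}}$ adds an exponentially small kernel supported in $\rho\ls1$. Thus (P) holds for $b'$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{rigid}.}
Let $\omega_1=(C_2/C_*)^4$. Fix $a\in(a_0,a_1]$ so close to $a_0$ that, for every $b$,
\begin{equation}\label{close}
\omega_{a,b}\leq2\omega_*\quad\text{wherever }\omega_{a,b}\leq\omega_1\text{ and }|x|<R(a_0).
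\end{equation}
This is possible because $\phi_0\geq\int_0^\phi(1+ae^{\eps t})^{-1}dt$, and the integrand converges uniformly for $t\leq\log\omega_1$ as $a\to a_0$.

In case (i) we also take $a\leq b_1$, and start from $b=a$. In case (ii) we start from $b=b_1$, and take $a$ so close to $1$ that $\omega_{a,b_1}\leq2\omega_*$ on $|x|<R(1)$. In both cases (H) and (P) hold at the start.

Suppose that they hold for $b$. Lemma \ref{next} gives (P) for $b'$. By Lemma \ref{improve} and \eqref{succ}, the left side of (H) is at most $C_2\omega_{a,b'}^{-n/2-3/4}\jb x^{-2n}$. This gives (H) for $b'$ where $\omega_{a,b'}\geq\omega_1$. Elsewhere (H) follows from \eqref{close} and the choice of $C_*$.

Thus (H) holds along a sequence $b\to0$. Since $\omega_{a,b}\to\infty$ on $|x|\geq R(a)$, we conclude that $h=0$ there. \hfill$\square$

\section{Gauge equivalence}\label{gauge}
The goal of this section is the first assertion of Theorem \ref{main}. By Propositions \ref{start} and \ref{rigid} we may assume that $L_1=L_2$ near infinity. By (S1) and (S2), $u_1^\theta=u_2^\theta$ there. It remains to prove the following.

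\begin{proposition}\label{global}
There is a gauge transformation, trivial near infinity, which takes $(M_2,L_2)$ to $(M_1,L_1)$.
\end{proposition}

Let $\mc V$ be the real span of the real and imaginary parts of the pairs $(u_1^\theta,u_2^\theta)$. Suppose that a distribution on $M_j$ with finite support annihilates $\mc V$. By (S1), (S3) and unique continuation, it is $L_j$ applied to a distribution with the same support. Counting orders gives two consequences. The $2$-jets of $\mc V$ at any point span the hyperplane defined by $L_j$. The evaluations at two distinct points are linearly independent.

Write $\Psi(p)=p'$ if there is $c=c(p)\neq0$ such that $u_1(p)=c\,u_2(p')$ for all $(u_1,u_2)\in\mc V$. This is an injective, partially defined map with closed graph, and it is the identity near infinity. Hence its domain is closed, and $\Psi$ and $c$ are continuous.

At a point $p$ of the domain, choose $u^0,\dots,u^n\in\mc V$ generically. Then $u_j^0\neq0$, and the quotients $u_j^i/u_j^0$ are coordinates, both at $p$ for $j=1$ and at $\Psi(p)$ for $j=2$. Matching these coordinates extends $\Psi$ to a local diffeomorphism near $p$. The quotient $u_1^0/(u_2^0\circ\Psi)$ extends $c$.

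Let $\mc O$ be the component, containing the end, of the interior of the domain. On $\mc O$ we have $c>0$, and the transform of $L_2$ by $(\Psi,c)$ annihilates every $u_1$. As in the proof of Lemma \ref{improve}, it follows that $\mc L_2=\vartheta\mc L_1$ with $\vartheta$ constant. Near infinity $\vartheta=1$. So $(\Psi,c)$ identifies $L_2$ with $L_1$ on $\mc O$, and we use this identification from now on.

Cut both manifolds along a large sphere, far inside the common end, and attach the same ball with the same coefficients. This gives operators, still denoted $L_j$, on closed manifolds $\hat M_j$.

\begin{lemma}\label{partner}
Let $\mc B\subset\mc O$ be a closed ball or a point, away from the cut. For every solution $u_1$ on $\hat M_1\setminus\mc B$ there is a solution $u_2$ on $\hat M_2\setminus\mc B$ which agrees with it on the part of $\mc O\setminus\mc B$ inside the cut.
\end{lemma}
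\begin{proof}
Let $\psi$ vanish near $\mc B$ and near the attached ball, with $d\psi$ supported in $\mc O$, and let $\psi=1$ elsewhere. Then $\psi u_1\in C_0^\infty(M_1)$ is the outgoing solution for the source $f=L_1(\psi u_1)\in C_0^\infty(\mc O)$. Let $u'$ be the outgoing solution on $M_2$ for the corresponding source. The plane waves agree on $\mc O$, so the two far fields agree by (S3). By (S1) and unique continuation, $u'=\psi u_1$ on $\mc O$. Take $u_2=u'+(1-\psi)u_1$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{global}.}
Suppose that there is a point $p_*\in\pl\mc O$. Identify neighbourhoods of $p_*$ and $\Psi(p_*)$ by the local extension of $(\Psi,c)$. Take $p\in\mc O$ close to $p_*$. Make an affine change of a fixed chart, obtaining coordinates $z$ centred at $p$ with $g_1(p)=g_0$. Let $\{|z|<\varrho\}$ be the largest such ball contained in $\mc O$.

Set $x=R(1)\varrho\,z/|z|^2$. On both $\hat M_j\setminus p$, apply \eqref{conf} so as to multiply the metric by $R(1)^2\varrho^2|z|^{-4}$ where $|x|\geq1/2$. We obtain two manifolds with the common end $E=\{|x|\geq1\}$, and $h=0$ for $|x|\geq R(1)$. The new first metric satisfies
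\[|\pl^\nu(g_1-g_0)|\leq C_\nu R(1)\varrho\,|x|^{-1-|\nu|},\]
and the new potential is a symbol of order $-3$. Since $R(1)$ depends only on $n$, (A1) holds when $p$ is close enough to $p_*$. Condition (A2) is clear, and (A3) is strong unique continuation at $p$ \cite{Ar}.

Next we normalize. The solutions on $\hat M_1\setminus p$ with a pole of finite order at $p$ have spanning $2$-jets at every other point $p'$. Indeed, let a distribution of order at most $2$ at $p'$ annihilate them. It annihilates $\ker L_1$, so it equals $L_1u$ for some $u$. Then $u$ annihilates every distribution at $p$ which is orthogonal to the finite-dimensional space $\ker L_1$. After subtracting an element of that space, $u$ is flat at $p$. So $u$ is supported at $p'$, and hence is a multiple of $\delta_{p'}$.

Choose finitely many of these solutions whose jets span along the sphere $|x|=R(1)$. Together with their partners from Lemma \ref{partner}, they satisfy (N1) and (N2). We arrange (N3) by a gauge transformation which is trivial for $|x|\geq R(1)$.

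Let $N_j$ be the part of $\hat M_j$ where $|x|<2R(1)$. For a solution $u_1$ on $N_1$, Lemma \ref{partner} gives $Wu_1=L_2(\mc Ju_1-u_2)$, where $\mc Ju_1-u_2$ has compact support in $N_2$. So $\mu$ annihilates all products of solutions on $N_2\times N_1$. The map $L_j:H_0^2(N_j)\to L^2(N_j)$ is an isomorphism onto the annihilator of the $L^2$ solutions. Splitting $\mu$ as in the proof of Proposition \ref{start} therefore gives a compactly supported solution of \eqref{int}.

Now Proposition \ref{rigid}(ii) applies. After a gauge transformation which is trivial on $|z|<\varrho$, the operators agree on a strictly larger ball. By unique continuation all pairs in $\mc V$ agree on it too. So that ball lies in $\mc O$, contrary to the choice of $\varrho$.

Hence $\mc O=M_1$. The map $\Psi$ is a proper injective local diffeomorphism, and so it is onto. \hfill$\square$

\section{Determining the metric}\label{last}
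We complete the proof of Theorem \ref{main}. Its two identities are \eqref{conf} for the gauge transformation constructed above. If $V_1=V_2=0$, the second one becomes
\[\Delta_{g_1}c=\lambda^2\big(c^{\frac{n+2}{n-2}}-c\big),\qquad c\to1\text{ at infinity}.\]
At a maximum greater than $1$ the left side would be nonpositive and the right side positive. A minimum less than $1$ is excluded in the same way. Thus $c=1$ and $\Psi^*g_2=g_1$. \hfill$\square$

\end{document}
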